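# Giroux torsion and a finite description of tight contact structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the tight contact structures on any closed oriented three-manifold admit a finite description. Up to contactomorphism, they are exactly the structures obtained from a finite list by inserting arbitrary amounts of Giroux torsion along fixed collections of disjoint tori. Consequently, on every closed three-manifold there is an algorithm which decides whether a contact structure is tight.

The main new ingredient is a gluing theorem: removing a layer of Giroux torsion from a tight contact manifold leaves it tight. Universal tightness is not assumed, and the theorem applies where the Heegaard Floer contact invariants vanish.

## 1. Introduction

A contact structure on a closed three-manifold is either overtwisted or tight. Eliashberg reduced the study of the first class to homotopy theory [El1]. For the second class, the two basic problems are to list its members on a given manifold and to recognize them. Complete classifications exist for lens spaces, torus bundles, circle bundles, and a number of other families [Gi2, Gi3, Ho1, Ho2].

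The strongest general result on the first problem is due to Colin, Giroux, and Honda [CGH1]; see [BC] for a recent application. They prove that a closed manifold carries finitely many tight contact structures of any given finite Giroux torsion, up to diffeomorphism. They also prove that every tight structure arises from one of finitely many structures by Lutz modifications along finitely many tori. This leaves two gaps, which they point out themselves. The tori may intersect, so the modifications do not commute. Moreover, the theorem does not say which modifications give tight structures. On a toroidal manifold, the set of tight ones could a priori be arbitrarily complicated, even noncomputable.

The second problem is usually approached by cutting and pasting. Alishahi, Földvári, Hendricks, Licata, Petkova, and Vértesi [AFH+] constructed bordered invariants which pair to give the contact class of [OS], so that tightness can be certified from the pieces of a manifold; see also [MV]. However, these invariants vanish in the presence of Giroux torsion [GHV], [AFH+, Corollary 4]. Convex surface methods have different limitations. Honda's state traversal [Ho3] decides tightness on a handlebody, but along a torus it has infinitely many states. Colin's theorem on gluing along tori [Co2] requires the pieces to be universally tight.

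### 1.1. Results

A torus $T$ in a contact manifold is *pre-Lagrangian* if it is a level $t=t_0$ in a neighborhood where the contact structure is
$$\cos t\,dx-\sin t\,dy=0. \tag{1.1}$$
To *insert $n$ twists* along $T$ is to replace it by $T^2\times[t_0,t_0+2\pi n]$ with the same equation. Given disjoint pre-Lagrangian tori $T_1,\dots,T_d$ in $(M,\xi)$ and $n\in\mathbb N^d$, let $\xi(n)$ be the result of inserting $n_j$ twists along $T_j$. We call $\{\xi(n)\}_{n\in\mathbb N^d}$ a *torsion family*. Here $0\in\mathbb N$, and $d=0$ is allowed.

Our main result closes both gaps.

**Theorem 1.** *On every closed oriented three-manifold $M$ there are finitely many torsion families such that a contact structure on $M$ is tight if and only if it is contactomorphic to a member of one of them.*

We make no assumption that tight structures have finite torsion. The "if" direction rests on the following gluing theorem.

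**Theorem 2.** *Let $T$ be a pre-Lagrangian torus in a compact contact three-manifold $(M,\xi)$, possibly with boundary.*

1. *If $\xi(n+1)$ is tight, then $\xi(n)$ is tight.*
2. *Let $M_\infty$ be obtained by cutting $M$ along $T$ and continuing (1.1) to infinity on both sides. Then $M_\infty$ is tight if and only if $\xi(n)$ is tight for every $n\ge0$.*

A stronger statement, for convex tori, is Theorem 4.1. The converse of (1) is false, and so is its convex version for half twists; see Section 6.

**Corollary 3.** *For every closed oriented three-manifold $M$ there is an algorithm which takes an open book decomposition of $M$ and decides whether the supported contact structure is tight.*

**Corollary 4.** *For every closed oriented three-manifold $M$, the number of contactomorphism classes of tight structures on $M$ with Giroux torsion at most $N$ is bounded by a polynomial in $N$.*

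For atoroidal manifolds, Theorem 1 and its corollaries follow from [CGH1]. The new content concerns toroidal manifolds, where there are typically infinitely many tight structures.

The proof has two independent parts. The first places every tight structure in one of finitely many torsion families. It follows the strategy of [CGH1, §4] and [CGH2], including their degree argument and their elimination of disks of contact, but works without a bound on torsion. The second part is Theorem 2. We run Honda's state traversal on a torus and control its infinitely many states by an argument in the style of Newman's diamond lemma. The device of attaching one layer in order to cancel another comes from [Ho4].

### 1.2. Further directions

The algorithm of Corollary 3 uses the finite list of Theorem 1 as built-in data, and our proof does not compute this list. We therefore do not obtain a single algorithm for all closed three-manifolds. Such an algorithm would follow from an effective version of Theorem 1.

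The list may also contain repetitions, and we do not determine when two of its members are contactomorphic. Finally, it would be interesting to have a bordered Floer invariant which is nonzero on all members of a tight torsion family.

### Organization

Section 2 reviews layers, invariant contact structures, and fibered domains. Section 3 constructs the torsion families. Section 4 proves Theorem 2. Section 5 deduces Theorem 1 and the corollaries, and Section 6 contains examples.

## 2. Preliminaries

### 2.1. Assumed background in contact geometry

Manifolds are oriented, and contact structures are positive and cooriented. We assume familiarity with convex surfaces [Gi1, Ho1], and we use Giroux's flexibility theorem without comment. Isotopies and contactomorphisms of manifolds with boundary are relative to the boundary. We need three further facts.

- Two tight structures on a ball which agree near the boundary are isotopic [El2].
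- A tight structure on a connected sum is a contact connected sum of tight structures [Co1]. The manifold $S^1\times S^2$ has a unique tight structure up to contactomorphism [El2].
- (*Isotopy discretization* [Co1], [Ho3, §3].) Two isotopic closed convex surfaces are joined by a finite sequence of convex surfaces in which consecutive terms are disjoint and cobound a product.

### 2.2. Invariant structures and layers

Let $P\to\Sigma$ be a circle bundle over a compact surface with nonempty boundary; $\Sigma$ may be nonorientable. A contact structure on $P$ is *invariant* if it is preserved by the local circle actions. Its Legendrian fibers project to a multicurve $\Gamma\subset\Sigma$. We only consider invariant structures for which $\partial P$ is convex and its dividing curves are fibers. The endpoints of $\Gamma$ then alternate with the dividing curves.

Such a structure is determined up to isotopy by $\Gamma$ and its germ along $\partial P$ [Lu]. Indeed, two invariant forms with the same $\Gamma$ can be rescaled to agree on the generator of the local action, and the linear interpolation between them is then contact. The structure is overtwisted if $\Gamma$ has a contractible closed component. When $\Sigma$ is orientable, it is tight otherwise, and every tight structure with such a boundary is isotopic to an invariant one [Gi3], [Ho2, §4].

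A *layer* is a contact structure on $T^2\times[0,1]$ with convex boundary. We write $LL'$ for $L$ stacked on top of $L'$. Similarly, $LV$ is the result of attaching the lower end of $L$ to a specified boundary component of $V$. A *standard layer* is $T^2\times[a,b]$ with the structure (1.1), with its ends perturbed to have two dividing curves each. Its *twisting* is $b-a$.

When $\Sigma$ is an annulus, we call $\Gamma$ a *tangle*, and we use the same symbol for a tangle and its layer. Stacking layers corresponds to stacking tangles. If all components of a tangle join the two ends, the layer is a *product*, that is, a translation-invariant neighborhood of a convex torus.

**Theorem 2.1** ([Gi2]; [Ho1, Theorems 2.2 and 2.3, §§4–5]).

1. *A tight layer is of one of two kinds. Either it is nonrotative, meaning that it is given by a tangle with no closed components and at least two arcs joining the two ends. Or it is the union of two nonrotative layers and a middle layer, which has two dividing curves at each end and is a union of basic slices.*
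2. *Fix two dividing curves at each end. For every $m\ge1$ there are exactly two tight layers with twisting in $[m\pi,(m+1)\pi)$, and both are standard. If the two slopes differ, there are finitely many tight layers with twisting less than $\pi$. The two basic slices with given ends are standard and have different relative Euler classes.*
3. *A tight solid torus with convex boundary is the union of a nonrotative layer and a solid torus with two dividing curves. For given dividing curves, the latter carries finitely many tight structures.*

We use only the existence of these factorizations. They need not be unique [Ho4].

A standard layer with twisting $\pi$ is a *half twist*, and one with twisting $2\pi$ is a *full twist*. The tangle of a half twist consists of one boundary-parallel arc at each end. The tangle of a full twist has in addition one essential closed curve. A convex torus with two dividing curves admits two full twists, distinguished by which of the two boundary intervals the lower arc cuts off. The upper arc cuts off the other interval.

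Consider $2k\ge4$ endpoints, numbered cyclically. Let $\cup_i$ be the tangle with these points at its upper end, in which one short arc joins $i$ to $i+1$ and all other arcs join the two ends. Let $\cap_i$ be its reflection. Isotopy of tangles gives the following relations.

- **(R1)** $\cap_{i\pm1}\cup_i$ is a product.
- **(R2)** $\cap_i\cup_i$ is overtwisted.
- **(R3)** Suppose $\{i,i+1\}$ and $\{j,j+1\}$ are disjoint. If $k\ge3$, then $\cap_j\cup_i=\cup_i\cap_j$ and $\cup_i\cup_j=\cup_j\cup_i$, where points keep their labels. If $k=2$, then $\cap_j\cup_i$ is a half twist.

Every nonrotative tight layer is a composition of products and layers $\cup_i$ and $\cap_i$.

### 2.3. Fibered domains

A *fibered domain* $Y\subset M$ is a regular neighborhood of a branched surface without boundary, foliated by intervals called *fibers*. Its boundary consists of a horizontal part $\partial_hY$ and a union $\partial_vY$ of vertical annuli. A surface in $Y$ is *horizontal* if it is transverse to the fibers. A *weight* is a solution of the branch equations which assigns a nonnegative integer to each sector. The weights are exactly the intersection numbers of closed horizontal surfaces with the fibers.

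Let $\xi$ be a contact structure on $M$ for which the fibers are Legendrian. For a weight $w$, let $\xi[w]$ be the structure which agrees with $\xi$ near $\overline{M\setminus Y}$, has Legendrian fibers, and makes $w$ more full turns than $\xi$ along each fiber. It is well defined up to isotopy. If $u$ is the weight of a horizontal torus, then $\xi[w+u]$ is the Lutz modification of $\xi[w]$ along that torus.

**Theorem 2.2** ([CGH1, §§2–3]; see also [CGH2, §1]). *Let $M$ be closed.*

1. *There are finitely many pairs $(Y,\xi)$ such that every tight contact structure on $M$ is isotopic to some $\xi[w]$.*
2. *(Amputation.) Fix a pair $(Y,\xi)$ and a constant $L$. The structures $\xi[w]$ for which $w\le L$ on some sector are all of the form $\xi'[w']$, for finitely many pairs $(Y',\xi')$ with fewer sectors.*

A horizontal surface is transverse to $\xi$, so its characteristic foliation is nonsingular. In particular, closed horizontal surfaces are unions of tori and Klein bottles.

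Let $c$ be a closed curve in a horizontal surface, with a preferred side. Its *degree* is the number of turns it makes relative to the characteristic foliation, with the sign chosen so that the degree is $1$ when $c$ bounds a disk on the preferred side. The degree does not change when the surface slides along the fibers.

## 3. Construction of the families

Consider a set of contact structures on a compact manifold, all with the same germ along the boundary. We say that it is *of finite type* if there are finitely many torsion families such that each of its elements is contactomorphic to a member of one of them. The other members need not be tight.

Finite unions of sets of finite type are of finite type. Likewise, suppose that the structures in a set agree near a surface. If their restrictions to the complementary pieces are of finite type, then so is the set.

**Proposition 3.1.** *The tight contact structures on a closed three-manifold form a set of finite type.*

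### 3.1. Graph manifolds

**Lemma 3.2.** *Let $P\to\Sigma$ be a circle bundle over a compact connected surface with nonempty boundary. Fix a convex germ along $\partial P$ whose dividing curves are fibers. The tight structures with this germ are of finite type.*

*Proof.* Take the germ to be invariant. We first check that every tight structure is isotopic to an invariant one. For orientable $\Sigma$ this was recalled in Section 2.2.

Otherwise, choose an arc in $\Sigma$ with orientable complement whose endpoints lie under Legendrian fibers. Make the annulus over it convex, keeping its boundary fixed. The boundary has twisting number zero, so the dividing curves of the annulus are closed. By tightness they are isotopic to fibers. We may therefore make the contact structure invariant near the annulus. Now cut along the annulus and apply the orientable case.

The resulting multicurve $\Gamma$ has fixed endpoints and no contractible closed components. Replace each maximal family of parallel two-sided closed components by one or two curves, according to parity. The number of components is then bounded in terms of $\Sigma$ and the number of endpoints. Hence only finitely many multicurves arise, up to diffeomorphisms of $\Sigma$ fixing the boundary. These diffeomorphisms lift to bundle automorphisms fixing $\partial P$.

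The torus over a two-sided closed component is pre-Lagrangian, and inserting a twist along it adds two parallel components. Thus each of the finitely many reduced multicurves gives one torsion family, and these families contain all the tight structures. ∎

**Lemma 3.3.** *Let $Z$ be a compact manifold which is cut by disjoint tori into Seifert fibered pieces, and fix a convex germ along $\partial Z$. Consider the tight structures with this germ for which each piece contains a Legendrian regular fiber of twisting number zero. They are of finite type.*

*Proof.* Remove from $Z$ product neighborhoods of the cutting tori and of $\partial Z$. Also remove tubular neighborhoods of the exceptional fibers and of one regular fiber in each piece. What remains is a circle bundle $P$.

Fix one of the given contact structures. After an isotopy, each component of $P$ contains a Legendrian fiber of twisting number zero, and hence any number of parallel copies of it. Push each component of $\partial P$ along a vertical annulus until it contains one of these copies, and make it convex. Its dividing curves are then fibers.

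The complement of $P$ consists of solid tori and layers. If the two ends of one of these layers have the same slope, add that layer to $P$. Factor each remaining layer and each solid torus as in Theorem 2.1, and add the nonrotative parts to $P$. The enlarged $P$ is still a circle bundle whose dividing curves are fibers, and each of its components has boundary.

Every torus along which we have cut now has two dividing curves, whose slope does not depend on the contact structure. After an isotopy, all of our structures therefore agree near these tori. Lemma 3.2 applies to $P$. Each solid torus carries finitely many tight structures. By Theorem 2.1(2), all but finitely many tight structures on each remaining layer are standard, and the standard ones lie in finitely many torsion families. ∎

### 3.2. Tori of nonzero degree

The next lemma is a form of the Degree Lemma of [CGH2]. We include a proof.

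**Lemma 3.4.** *Let $T\subset Y$ be a horizontal torus of weight $u$. Let $c\subset T$ be an essential simple closed curve of degree $d\ne0$, lying in a neighborhood of $\partial Y$ on which all the $\xi[w]$ agree. Then there is an $L$ such that $\xi[w+|d|u]$ is contactomorphic to $\xi[w]$ whenever $w\ge Lu$.*

*Proof.* Perturb $c$ so that its tangencies with the characteristic foliation are nondegenerate. Their number $R$ does not depend on $w$. Put $L=R+2$ and suppose that $w\ge Lu$.

Let $\mathcal F$ be the characteristic foliation of $T$ for $\xi[w-Lu]$. In any coordinates $(x,y)\in\mathbb R^2/\mathbb Z^2$ on $T$, the structure $\xi[w]$ contains the region
$$\theta(x,y)\le t\le\theta(x,y)+2\pi L$$
with equation (1.1). Here $\theta$ is the angle function of $\mathcal F$.

Perturb $T$ so that $\mathcal F$ is Morse–Smale. Its closed leaves cut $T$ into annuli. Closed leaves have degree zero, so $c$ is not parallel to them and crosses every annulus. An arc which crosses a Reeb annulus must have a tangency with $\mathcal F$. Hence at most $R$ of the annuli are Reeb annuli.

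Choose the coordinates so that each circle $x=\mathrm{const}$ is either a closed leaf or transverse to $\mathcal F$. Then $\theta$ lifts to a real function on $\mathbb R\times S^1$ which lies in $\pi\mathbb Z$ exactly on the closed leaves. Its values at the two ends of an annulus differ by $\pm\pi$ for a Reeb annulus, and agree otherwise. Therefore
$$\theta(x+1,y)=\theta(x,y)+2\pi m,\qquad 2|m|\le R,$$
and $\theta-2\pi mx$ varies by at most $(2R+2)\pi$. Up to sign, $d$ is $m$ times the intersection number of $c$ with a closed leaf. So $m$ is nonzero and divides $d$.

By the choice of $L$, the region above contains a subregion $t=2\pi mx+a+s$, $s\in[0,1]$, for some constant $a$. Let $\chi(s)$ increase from $0$ to $1$ and be constant near the endpoints, and let $\epsilon$ be the sign of $m$. In the coordinates $(x,y,s)$, put
$$\Theta=2\pi mx+a+s+2\pi|m|\chi,\qquad 
\alpha_r=\cos\Theta\,(dx+r\epsilon\chi'\,ds)-\sin\Theta\,dy .$$
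Then
$$\alpha_r\wedge d\alpha_r=\bigl(1+2\pi|m|(1-r)\chi'\bigr)\,dx\wedge dy\wedge ds,$$
so $\alpha_r$ is contact for $0\le r\le1$.

The form $\alpha_0$ defines $\xi[w+|m|u]$. The form $\alpha_1$ defines the pullback of $\xi[w]$ under the Dehn twist $(x,y,s)\mapsto(x+\epsilon\chi(s),y,s)$. By Gray's theorem, the two structures are contactomorphic. Repeat this $|d/m|$ times. ∎

### 3.3. Proof of Proposition 3.1

A connected sum of torsion families is a torsion family. By Section 2.1, we may therefore assume that $M$ is irreducible.

Suppose first that $M$ is a torus bundle. It carries finitely many tight structures of torsion zero, up to contactomorphism [CGH1, Théorème 6]. Any other tight structure contains a copy of $T^2\times[0,2\pi]$ with the structure (1.1), and its middle torus is incompressible. There are finitely many incompressible tori in $M$ up to diffeomorphism, and each cuts $M$ into interval bundles. Each piece contains half of the torsion layer, and hence a Legendrian curve of twisting number zero of any prescribed slope. Lemma 3.3 applies.

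From now on, $M$ is not a torus bundle. By Theorem 2.2(1), it suffices to treat the tight structures of the form $\xi[w]$ for one pair $(Y,\xi)$. We use induction on the number of sectors, the case $Y=\emptyset$ being trivial. By Theorem 2.2(2), we may discard all $w$ which are at most a given constant on some sector. In particular, we may assume that some weight is positive on every sector.

**Step 1: the vertical annuli.** Doubling a positive weight gives a union of horizontal tori which meets every fiber. Thicken these tori along the fibers until they contain $\partial_hY$. This writes
$$Y=N\cup E,$$
where $N$ is a disjoint union of thickened tori and $E$ is an interval bundle over a compact surface. The horizontal boundary of $E$ lies in $\partial N$; call its components *faces*. The vertical boundary of $E$ is $\partial_vY$.

Let $c$ be a boundary curve of a vertical annulus. Suppose that $c$ is essential in $\partial N$ and has degree $d\neq0$. Apply Lemma 3.4 to the torus containing $c$, pushed slightly into $N$. If $w\ge(L+|d|)u$, we may subtract $|d|u$ from $w$ without changing the contactomorphism type. Repeating this, we see that every $\xi[w]$ is contactomorphic to one whose weight is bounded on some sector. The induction hypothesis then finishes the proof.

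We may thus assume that all essential boundary curves have degree zero. Take the side of the adjacent face as the preferred side. The two boundary curves of a vertical annulus have the same degree, so each annulus is of one of three kinds:

- *essential* (degree $0$): both curves are essential in $\partial N$;
- *outer* (degree $1$): both curves bound disks in $\partial N$ on the side of the face;
- *inner* (degree $-1$): both curves bound disks in $\partial N$ on the other side.

Since we may assume that $w$ is large, all our structures can be made to agree on a collar of $\partial_hY$ in which they make as many turns as we wish. Remove this collar from $Y$, which lengthens the vertical annuli. Along an essential annulus, the angle between the contact planes and the annulus lifts to a real function which is monotone on each fiber. If the annulus is long enough, one level set of this function is a closed curve along which the contact planes are tangent to the annulus. Hence each essential annulus contains a Legendrian core of twisting number zero, common to all our structures.

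**Step 2: removing outer and inner annuli.** We modify $Y$ by two operations, each of which lowers the number of vertical annuli. They may divide our set of contact structures into finitely many subsets and change the structures by isotopy. They preserve the decomposition $Y=N\cup E$ and the property that the structures in each subset agree near $\overline{M\setminus Y}$.

*(a) Suppose that a component of $E$ is $D^2\times I$.* Take a cocore disk whose boundary is a fixed Legendrian curve with negative twisting number, in the region where the structures agree. For each structure, make the disk convex. By tightness there are finitely many possible dividing sets. For each of them, isotope the corresponding structures to agree near the disk, and cut $Y$ along it.

*(b) Suppose that an inner annulus $A$ and its two disks form a sphere component of $\partial Y$.* This sphere bounds a ball in $M$. If the ball lies on the side away from the adjacent component of $Y$, add it to $E$ as a copy of $D^2\times I$, absorbing any parts of $Y$ inside it. Otherwise, use Eliashberg's theorem to make all the structures agree on the ball, and delete from $Y$ everything inside it.

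We claim that (a) or (b) applies whenever some annulus is not essential. Suppose that (a) does not apply. Then no face is a disk, so every face contained in a disk of $\partial N$ is adjacent to an inner annulus. In particular, inner annuli exist.

Let $A$ be an inner annulus, with disks $D_1,D_2\subset\partial N$. These disks are disjoint. Otherwise, say, $D_1\subset D_2$, and $A\cup(D_2\setminus D_1)$ is a closed surface. It is one-sided, since the side of $D_2\setminus D_1$ facing away from $N$ meets the $E$ side of $A$ along $\partial D_1$ and the opposite side of $A$ along $\partial D_2$. It is also homologous mod $2$ to the singular sphere $D_1\cup A\cup D_2$. This is impossible, because $\pi_2(M)=0$.

Thus $D_1\cup A\cup D_2$ is an embedded separating sphere. Let $W(A)$ be the side which does not contain the part of $E$ adjacent to $A$. Choose $A$ so that $W(A)$ is minimal under inclusion.

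Suppose that $D_1$ or $D_2$ contains a face. This face is adjacent to an inner annulus $A'\subset W(A)$. Each disk of $A'$ lies either in $D_1\cup D_2$ or on a torus inside $W(A)$, so $W(A')\subsetneq W(A)$. This contradicts minimality. Hence $D_1\cup D_2\subset\partial Y$, and (b) applies.

**Step 3: the remaining graph manifold.** All vertical annuli are now essential. Each component of the base of $E$ is therefore an annulus, a Möbius band, a torus, or a Klein bottle. Enlarge $Y$ slightly so that its boundary is convex, and cut it along the middle tori of $N$. There are three kinds of pieces.

1. A piece containing a bundle over an annulus or a Möbius band is Seifert fibered, with the cores of the vertical annuli as regular fibers. By Step 1, it contains a Legendrian regular fiber of twisting number zero.

2. A piece may be the twisted interval bundle over a Klein bottle. It comes from an original component of $E$ whose base was a Klein bottle with holes. Cap each hole of the zero section with one of the two corresponding disks, pushed into $N$. This gives a horizontal Klein bottle $K$, in a region where the isotopies of Step 2 changed nothing. By Kneser's theorem, the characteristic foliation of $K$ has a closed leaf. The leaf is two-sided in $K$, since the contact planes are orientable and split along it as its tangent line plus the normal line of $K$. So it is a regular fiber for one of the two Seifert fibrations of the piece, and it has twisting number zero. Divide our structures into subsets according to which fibration occurs.

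3. Every other piece is a thickened torus, which we merge with a neighboring piece when there is one. Since $M$ is not a torus bundle, a component of $Y$ consisting only of such pieces is $T^2\times I$. Fiber it by circles parallel to the dividing curves at one end. It then contains a Legendrian fiber of twisting number zero.

Lemma 3.3 now applies to $Y$, and the structures agree outside $Y$. This proves Proposition 3.1. ∎

## 4. Gluing

Let $(M,\xi)$ be a compact contact manifold. For a convex torus $S$ in its interior, let $V_S$ be the manifold cut open along $S$.

Suppose that $S$ has two dividing curves, and let $\tau$ be one of the two full twists at $S$. The symbol $M_S^\tau$ has one of the following two meanings, fixed throughout the section:

- **(I)** the manifold obtained by inserting $\tau$ at $S$;
- **(II)** the open manifold obtained by attaching an infinite stack of copies of $\tau$ to each of the two copies of $S$ in $\partial V_S$.

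In both cases $V_S\subset M_S^\tau$. Call $S$ *good* if it has two dividing curves and $M_S^\tau$ is tight for some $\tau$.

**Theorem 4.1.** *If $(M,\xi)$ contains a good torus, then $\xi$ is tight.*

We will show that every convex torus isotopic to a good one has tight complement.

**Lemma 4.2.** *Let $S$ and $S'$ be convex tori with two dividing curves which cobound a layer. If $S$ is good, then so is $S'$.*

*Proof.* The layer lies in $V_S$, so it is tight. If it is nonrotative, it is a product and there is nothing to prove. Otherwise, by Theorem 2.1(1), we may assume that it is a basic slice $\beta$.

Let $M_S^\tau$ be tight. Then the union $\tau\beta$ is tight, so it is a standard layer by Theorem 2.1(2). Cutting this standard layer at a different level gives $\tau\beta=\beta'\tau'$, where $\tau'$ is a full twist at $S'$ and $\beta'$ is a basic slice with the same ends as $\beta$. Full twists have relative Euler class zero, so $\beta'=\beta$.

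In case (I), this identity gives $M_S^\tau\cong M_{S'}^{\tau'}$. In case (II), it shows that $\beta$ and the adjacent stack together form a single standard half-infinite layer, on either side. The same conclusion follows. ∎

Now let $S$ have $2k\ge4$ essential dividing curves. Suppose that on one side of $S$ there is a layer $\cup_i$ having $S$ as its upper end. We write $V_S=\cup_iV'$, and call the torus $S'$ at the other end of the layer a *reduction* of $S$ at $i$. It has $2k-2$ dividing curves. The manifold $V_{S'}$ is obtained from $V'$ by attaching the same layer to the other copy of $S$.

**Lemma 4.3.** *In this situation, $V'\cong\cap_{i\pm1}V_S$. Consequently:*

1. *the triple $(M,\xi,S')$ is determined up to contactomorphism by $S$, the index $i$, and the side;*
2. *if $V_{S'}$ is tight, then $V_S$ is tight.*

*Proof.* By (R1), $\cap_{i\pm1}V_S=\cap_{i\pm1}\cup_iV'\cong V'$. This gives (1). It also embeds $V_S$ in $V'\subset V_{S'}$, which gives (2). ∎

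Call a convex torus *admissible* if some sequence of reductions, possibly empty, turns it into a good torus. By Lemma 4.3(2), an admissible torus has tight complement. The heart of the proof is that the choice of reductions does not matter.

**Lemma 4.4.** *Every reduction of an admissible torus is admissible.*

*Proof.* We use induction on the number $2k\geq4$ of dividing curves of the admissible torus $S$. Let $S_1$ be an admissible reduction of $S$, at $i$. Let $S_2$ be any reduction of $S$, at $j$. Put $V=V_S$ and write $V=\cup_iV_1$.

If $S_1$ and $S_2$ have a common reduction $S_3$, we are done: $S_3$ is admissible by induction, and hence so is $S_2$.

*Case 1: the two reductions are on opposite sides of $S$.* Since $V_1\cong\cap_{i+1}V$, the manifold $V_1$ still contains a layer $\cup_j$ at its other boundary component. By Lemma 4.3(1), we may assume that the two layers have disjoint interiors. Together they form a layer $\cap_j\cup_i$ between $S_1$ and $S_2$. It lies in the tight manifold $V_{S_1}$, so $j\ne i$ by (R2).

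If $j=i\pm1$, this layer is a product, and $S_2$ is admissible because $S_1$ is. Otherwise (R3) applies. For $k\ge3$, the middle torus of the factorization $\cup_i\cap_j$ is a common reduction of $S_1$ and $S_2$. For $k=2$, the torus $S_1$ is good, and Lemma 4.2 shows that $S_2$ is good.

*Case 2: the two reductions are on the same side of $S$.* Write
$$V=\cup_iV_1=\cup_jV_2 .$$
If $j=i$, apply Lemma 4.3(1). If $j=i\pm1$, then $V_1\cong\cap_jV=\cap_j\cup_jV_2$ is overtwisted, which is impossible. So we may assume that $\{i,i+1\}$ and $\{j,j+1\}$ are disjoint.

Suppose that $k\ge3$. There is an $l\in\{i-1,i+1\}$ such that $\{l,l+1\}$ is also disjoint from $\{j,j+1\}$. Then
$$V_1\cong\cap_l\cup_jV_2=\cup_j\cap_lV_2 .$$
Hence $V=\cup_i\cup_jV_3=\cup_j\cup_iV_3$ for some $V_3$. In view of Lemma 4.3(1), this gives a common reduction.

It remains to treat $k=2$, where we may take $i=1$ and $j=3$. The torus $S_1$ is good and carries the endpoints $3$ and $4$. Let $\tau$ be a full twist for which $M_{S_1}^\tau$ is tight.

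We first determine $\tau$. The manifold
$$\cap_3\cup_1V_1=\cap_3V=\cap_3\cup_3V_2$$
is overtwisted. The layer $\cap_3\cup_1$ is the half twist whose lower arc joins $3$ directly to $4$. One of the two full twists at $S_1$ begins with this half twist, so $\tau$ must be the other one. That is, the lower arc of $\tau$ joins $3$ to $4$ the long way around the annulus, and its upper arc joins them directly.

Let $\Lambda$ be the tangle with four endpoints at each end which consists of

- two short arcs $(2,3)$ and $(4,1)$ at the lower end,
- one essential closed curve, and
- two short arcs $(1,2)$ and $(3,4)$ at the upper end.

In $\Lambda\cup_1$, the arcs $(2,3)$, $(1,2)$, and $(4,1)$ combine into a single arc joining $3$ to $4$ the long way. Therefore
$$\cup_1\tau=\Lambda\cup_1 .$$
The tangle $\Lambda$ is unchanged by the rotation exchanging $(1,2)$ with $(3,4)$. So there is also a full twist $\tau'$ at $S_2$ with $\cup_3\tau'=\Lambda\cup_3$. It follows that
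$$\cup_1\tau V_1=\Lambda V=\cup_3\tau'V_2 .$$

In case (I), regluing the two copies of $S$ turns the left side into $M_{S_1}^\tau$ and the right side into $M_{S_2}^{\tau'}$. In case (II), the same calculation applies with the closed curve of $\Lambda$ replaced by two infinite stacks of closed curves, one adjacent to the lower arcs and one to the upper arcs. In either case $M_{S_2}^{\tau'}\cong M_{S_1}^\tau$ is tight, so $S_2$ is good. ∎

*Proof of Theorem 4.1.* Let $S$ be admissible, and let $S'$ be a convex torus which cobounds a layer with $S$. We claim that $S'$ is admissible.

The layer lies in $V_S$, so it is tight. By Theorem 2.1(1), it is a composition of products, basic slices, and layers $\cup_i$ and $\cap_i$. We cross these one at a time.

- Crossing a product changes nothing.
- Crossing a basic slice preserves goodness, by Lemma 4.2.
- A step which lowers the number of dividing curves is a reduction. It preserves admissibility by Lemma 4.4.
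- After a step which raises the number of dividing curves, the new torus reduces to the old one. It is therefore admissible by definition.

This proves the claim. By isotopy discretization, every convex torus isotopic to a good torus is admissible, and so has tight complement.

If $\xi$ had an overtwisted disk, we could isotope the good torus off this disk and perturb it to be convex. Its complement would then be overtwisted, a contradiction. ∎

*Proof of Theorem 2.* Near $T$, choose a level torus of (1.1) with rational slope. Perturb it to a convex torus $S$ with two dividing curves. Inserting a twist along $T$ is the same as inserting one of the two full twists $\tau$ at $S$. Thus $M_S^\tau$ is $(M,\xi(1))$ in case (I), and it is $M_\infty$ in case (II).

Apply Theorem 4.1 with $\xi(n)$ in place of $\xi$. Case (I) gives (1). Since $M_\infty$ is the same for every $n$, case (II) gives one direction of (2). For the other direction, an overtwisted disk in $M_\infty$ lies in a compact subset, and this subset embeds in $(M,\xi(n))$ for large $n$. ∎

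## 5. The finite description and its consequences

*Proof of Theorem 1.* By Proposition 3.1, finitely many torsion families contain all the tight structures on $M$, up to contactomorphism. Let $\{\xi(n)\}_{n\in\mathbb N^d}$ be one of them, and put
$$D=\{n\in\mathbb N^d:\xi(n)\text{ is tight}\}.$$
By Theorem 2(1), if $n\in D$ and $n'\le n$ in every coordinate, then $n'\in D$.

By Dickson's lemma, $\mathbb N^d\setminus D$ has finitely many minimal elements. Let $K$ exceed all their coordinates. Then membership of $n$ in $D$ depends only on the numbers $\min(n_j,K)$. So $D$ is a finite union of sets in which each coordinate is either fixed or ranges over all integers at least $K$.

Each such set indexes a torsion family whose members are all tight. Replace each of the original families by the finitely many families obtained in this way. ∎

*Proof of Corollary 3.* An open book is given by its page and a word in Dehn twists. We use two observations.

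First, there is a procedure which takes two open books and halts exactly when they support contactomorphic structures. By the Giroux correspondence [Gi4, BHH, LV], it suffices to search through their positive stabilizations for a diffeomorphism of pages conjugating one monodromy to the other.

Second, for a fixed torsion family, an open book for $\xi(n)$ can be computed from $n$. To see this, cut $M$ along convex tori near the $T_j$, and fix a partial open book for the result. Attaching a full twist to a boundary torus is a fixed finite sequence of contact handle attachments, and so is the final regluing. Each handle attachment is an explicit operation on partial open books [HKM, JZ]. The data involved are finite and depend only on the family.

Now let an open book for $(M,\xi)$ be given, and run two searches in parallel.

- The first compares $\xi$ with all members of the families in Theorem 1, dovetailing the comparisons. It halts exactly when $\xi$ is tight.
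- The second compares $\xi$ with its connected sum with the overtwisted structure on $S^3$ homotopic to the standard one. By [El1], it halts exactly when $\xi$ is overtwisted.

Exactly one of the two searches halts, and this decides whether $\xi$ is tight. ∎

*Proof of Corollary 4.* The torsion of $\xi(n)$ is at least $\max_jn_j$. A family with $d$ tori therefore has at most $(N+1)^d$ members of torsion at most $N$. Sum over the families of Theorem 1. ∎

## 6. Examples

**Example 6.1.** On $T^3$, one family suffices. By the classification of Kanda and Giroux [Ka, Gi2], every tight structure is contactomorphic to
$$\cos(2\pi nz)\,dx-\sin(2\pi nz)\,dy=0$$
for some $n\ge1$. These are obtained from the case $n=1$ by inserting twists along $z=0$.

**Example 6.2.** The converse of Theorem 2(1) is false. Stack two basic slices of opposite signs, with slopes $-1,-2,-3$. The resulting layer is tight and has relative Euler class zero [Ho1]. Inserting a twist along a pre-Lagrangian torus in one of the slices does not change this class. The standard layers with these ends have nonzero relative Euler class, so the new layer is overtwisted by Theorem 2.1(2). Thus a torsion family can contain both tight and overtwisted members.

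**Example 6.3.** Full twists cannot be replaced by half twists in Theorem 4.1. Stack two half twists along a convex torus $S$ so that their arcs at $S$ cut off the same boundary interval. These arcs form a contractible closed curve, so the union is overtwisted.

Now insert at $S$ the half twist whose arcs both cut off the other interval. The new tangle has two essential closed curves and no contractible one, so the new layer is tight. Removing a half twist can therefore destroy tightness, while removing a full twist cannot.
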